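\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{ex}[subsection]{Example}

\title[Moduli of flat unitary bundles]
{Moduli spaces of flat unitary bundles\\ are of Fano type up to an abelian factor}
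\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Given a smooth complex projective variety $X$, let $M_V(X,n)$ be the moduli space of semistable bundles of rank $n$ with vanishing rational Chern classes. This is a projective scheme whose points are the conjugacy classes of representations $\pi_1(X)\to U(n)$. For curves, its shape is known from the work of Ramanan \cite{R} and of Drezet and Narasimhan \cite{DN}:

\begin{thm}\label{thm:curve}
Let $C$ be a smooth projective curve of genus at least two. The moduli space $SU_C(n)$ of semistable bundles with trivial determinant is a Fano variety, and tensor product gives a finite \'etale cover $\Pic^0(C)\times SU_C(n)\to M_V(C,n)$.
\end{thm}

There are extensions to parabolic bundles \cite{MY,SZ} and to classical groups \cite{ZZ}, for which the Fano condition has to be relaxed. A normal projective variety $N$ is of \emph{Fano type} if there is an effective $\Q$-divisor $\Delta$ such that $(N,\Delta)$ is klt and $-(K_N+\Delta)$ is ample. It is of \emph{Calabi--Yau type} if instead $(N,\Delta)$ is klt and $K_N+\Delta\sim_\Q 0$.

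The problem that we solve here is to extend theorem \ref{thm:curve} to varieties of arbitrary dimension. The arguments for curves use the smoothness of the moduli stack and a Riemann--Roch computation of its canonical class, and neither is available when $\dim X>1$. For general Chern classes there can be no such extension: moduli spaces of sheaves can be of general type \cite{Li}, and they can have arbitrary singularities \cite{Va}. When the Chern classes vanish, Goldman and Millson \cite{GM} showed that the deformation spaces are quadratic cones. The closest global result is Arapura's extension \cite{Ar} of Hitchin's integrable system \cite{H2} to higher dimensions, according to which a component containing a stable bundle is dominated by an abelian variety. Domination by an abelian variety does not control the singularities, and it does not give positivity of the anticanonical class. Our main result supplies both.

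\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety, and let $N$ be the normalization of an irreducible component of $M_V(X,n)_{red}$. Then there are an abelian variety $A$, a variety $F$ of Fano type, and a finite surjective morphism
$$A\times F\longrightarrow N$$
which is \'etale in codimension one.
\end{thm}

Either factor may be a point. No assumption is made on $X$, on the rank, or on the component.

\begin{cor}\label{cor:main}
With $N$ as above:
\begin{enumerate}
\item $N$ is of Calabi--Yau type. In particular, it has rational singularities and is Cohen--Macaulay.
\item $H^i(N,L)=0$ for $i>0$ and any nef and big line bundle $L$.
\item The ring $\bigoplus_{m\ge 0}H^0(N,L^m)$ is finitely generated for every line bundle $L$.
\item If the smooth locus of $N$ has finite fundamental group, then $N$ is of Fano type.
\end{enumerate}
\end{cor}

The proof makes no attempt to compute $K_N$. We use the fact that the cotangent bundle of an open subset of $N$ can be completed to a proper integrable system of locally finite volume. Sections 3 and 4 treat any variety with this property. (See \cite{BEHLV} for recent work on integrable cotangent bundles.) The finiteness of the volume gives the Calabi--Yau boundary, and the resultant of the hamiltonians is a plurianticanonical form. If $-K_N$ is not big, then $N$ is swept out by rational maps from a fixed abelian variety $A$. The main point is that the derivatives of these maps satisfy monic equations with regular coefficients. They are therefore uniformly bounded, so the maps lie in a compact family, and this family produces the cover. The completion is constructed in section 5 from Higgs bundles. The last section has examples showing that theorem \ref{thm:main} is sharp.

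Varieties are irreducible and defined over $\C$. A finite surjective morphism of normal varieties which is \'etale in codimension one will be called \emph{quasi-\'etale}. We refer to \cite{KM} for klt pairs and to \cite{Mu} for abelian varieties.

\section{Subsets of hyperk\"ahler manifolds}

We need one fact from hyperk\"ahler geometry. It is a form of Verbitsky's desingularization theorem \cite{Ve} (see also \cite[\S 2]{Ar}), and we include a short proof.

Let $I,J$ be anticommuting complex structures defining a hyperk\"ahler manifold. A submanifold is \emph{quaternionic} if its tangent spaces are stable under $I$ and $J$. It is then hyperk\"ahler for the induced metric. Its second fundamental form $\beta$ satisfies $IJ\beta(u,v)=\beta(Iu,Jv)=JI\beta(u,v)$, so it is totally geodesic.

\begin{lemma}\label{lem:branches}
Let $S$ be a closed subset of a hyperk\"ahler manifold which is analytic for both $I$ and $J$. The local branches of $S$ at a point $p$ are the same for $I$ and $J$. Each one is a quaternionic submanifold, determined by its tangent space at $p$. In particular, all components of $S$ have even complex dimension.
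\end{lemma}

\begin{proof}
The points at which $S$ is smooth for both structures are dense, and $S$ is a quaternionic submanifold near them. Let $S_1$ be an $I$-branch at $p$. Choose such points $p_j\in S_1$ converging to $p$, with tangent spaces $T_j$ converging to a subspace $T$.

The metric is Einstein, so the hyperk\"ahler structure is real analytic. Fix a small $\delta>0$. For large $j$, the image under $\exp_{p_j}$ of the $\delta$-ball in $T_j$ is a quaternionic submanifold contained in $S_1$, because this holds near the origin and persists by analytic continuation. In the limit, the same is true for $\exp_p$ and $T$. As $S_1$ is irreducible and has the same dimension as $T$, its germ is that of $\exp_p(T)$. These submanifolds are also $J$-complex, so they are the $J$-branches as well.
\end{proof}

\section{Integrable completions of cotangent bundles}

In this section and the next, $N$ is any normal projective variety of dimension $k>0$. A function or form $\alpha$ on a variety with a $\C^*$-action has weight $i$ if $t^*\alpha=t^i\alpha$.

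\begin{defn}\label{def:completion}
An \emph{integrable completion} for $N$ consists of a normal quasiprojective variety $Z$ of dimension $2k$ with a $\C^*$-action, an algebraic symplectic form $\omega$ of weight one on $Z_\reg$, and a proper morphism $h=(f_1,\dots,f_k):Z\to\C^k$, such that:
\begin{enumerate}
\item[(a)] The $f_i$ Poisson commute and have the same weight $d>0$, and $\dim h^{-1}(0)=k$.
\item[(b)] Compact subsets of $Z$ have finite volume for the measure $|\omega^k|^2$.
\item[(c)] $Z$ has an invariant open subset $Z^0=\Spec_N\bigoplus_{i\ge0}\mathcal R_i$, where $\mathcal R_i$ has weight $i$ and $\mathcal R_0=\OO_N$. Over a dense open set $N^\circ\subseteq N_\reg$, it is isomorphic to $T^*N^\circ$ with its usual action and symplectic form.
\end{enumerate}
\end{defn}

Fix such a completion. By semicontinuity and scaling, all fibers of $h$ have dimension at most $k$, so $h$ is surjective. Replacing the $f_i$ by powers, we assume that $d>k$. Let $\epsilon$ be the vector field generating the action, and let $\pi$ denote the projection of $Z^0$, or of a cotangent bundle, to its base. The $1$-form $\lambda=\iota_\epsilon\omega$ is regular on $Z_\reg$, and it restricts to the tautological form on $T^*N^\circ$.

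\begin{lemma}\label{lem:fibers}
A general fiber of $h$ lies in $Z_\reg$. Its components are abelian varieties, on which the hamiltonian fields of the $f_i$ form a basis of the invariant vector fields.
\end{lemma}

\begin{proof}
By normality, the hamiltonian fields extend to commuting derivations of $\OO_Z$. These generate local flows \cite{K}, which preserve $Z_\reg$ and the compact fibers of $h$. So they are complete, and $\C^k$ acts on $Z$.

For general $b$, the set $h^{-1}(b)\cap Z_\reg$ is dense in $h^{-1}(b)$, and $h$ is a submersion along it. Each of its components is then an orbit $\C^k/\Lambda$ with $\Lambda$ discrete. The measure induced on this orbit by $|\omega^k|^2$ is a Haar measure. By (b) and Fubini's theorem, it is finite for almost all $b$. For such $b$ the orbits are compact, and so $h^{-1}(b)\subset Z_\reg$. Therefore the Zariski closed set $h(Z-Z_\reg)$ is not all of $\C^k$, and the lemma follows.
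\end{proof}

\begin{lemma}\label{lem:tensors}
\begin{enumerate}
\item If $g$ is a regular function on an open set $N'\subseteq N$, then $f_i(dg)$ extends from $N'\cap N^\circ$ to a regular function on $N'$. In particular, $h|_{T^*N^\circ}$ extends to a morphism $h:T^*N_\reg\to\C^k$.
\item There is an effective divisor $W\in|-d^kK_N|$ such that $(\pi,h):T^*U\to U\times\C^k$ is finite, where $U=N_\reg-W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking the Poisson bracket of $f_i$ with $\pi^*g$ a total of $d$ times gives $\pm d!\,\pi^*(f_i(dg))$. Brackets of regular functions are regular because $Z$ is normal. So this is a regular function of weight zero on $Z^0|_{N'}$, that is, a regular function on $N'$. Letting $g$ run through linear combinations of local coordinates shows that the coefficients of $f_i$ are regular on $N_\reg$.

The set $h^{-1}(0)\cap T^*N^\circ$ is conical of dimension $k$, so it meets a general cotangent space only at the origin. Hence the resultant of $f_1,\dots,f_k$, viewed as forms of degree $d$ on the cotangent spaces, is a nonzero section of $(\det T_{N_\reg})^{\otimes d^k}$. Let $W$ be its divisor. Over $U$ the forms have no nontrivial common zero, and this implies finiteness.
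\end{proof}

For bundles on a curve, $W$ is supported on the wobbly locus, which is the complement of Laumon's set of very stable bundles \cite{La,PP}.

We will use the following case of a theorem of Ambro \cite[0.2]{Am}: if $Y\to N$ is a surjective morphism with connected fibers between normal projective varieties, and $Y$ is of Calabi--Yau type, then so is $N$.

\begin{prop}\label{prop:CY}
$N$ is of Calabi--Yau type.
\end{prop}

\begin{proof}
Identify $N$ with the fixed locus of $Z^0$, and let
$$Y=\Proj_N\bigoplus\mathcal R_i=(Z^0-N)/\C^*.$$
This is a normal projective variety, and the general fiber of $Y\to N$ is $\PP^{k-1}$. So it is enough to treat $Y$.

The form $\eta=\iota_\epsilon\omega^k$ has weight $k$, is killed by $\iota_\epsilon$, and has no zeros on $Z^0_\reg-N$. For nonzero $c\in\C^k$, the expression
$$\sigma_c=\frac{\eta^{\otimes d}}{(\sum c_if_i)^k}$$
has weight zero, so it descends to a rational $d$-canonical form on $Y$. Write its divisor as $-d\Delta_c$. Then $K_Y+\Delta_c\sim_\Q0$. If $\sigma_c$ vanished along a divisor of $Y$, its pullback would vanish along a divisor of $Z^0-N$, and it does not. Thus $\Delta_c$ is effective.

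Computing on a log resolution, we see that $(Y,\Delta_c)$ is klt if and only if $\int_Y|\sigma_c|^{2/d}<\infty$. Average this integral over $c$ with respect to the standard Gaussian measure. Since $k<d$, the mean of $|\sum c_if_i|^{-2k/d}$ is a finite constant times $\|h\|^{-2k/d}$. So the average is a constant multiple of
$$\int_Y\frac{|\eta|^2}{\|h\|^{2k/d}}.$$
A local section $s$ of the quotient map gives a trivialization in which $\omega^k=t^{k-1}dt\wedge s^*\eta$. Integrating over the disk $|t|^d\|h\circ s\|\le1$ identifies the last integral with a constant multiple of the volume of $\{\|h\|\le1\}$. This is finite by (b). Therefore $(Y,\Delta_c)$ is klt for almost every $c$.
\end{proof}

\section{The anticanonical divisor}

The aim of this section is to prove:

\begin{thm}\label{thm:split}
If $N$ has an integrable completion, then there is a quasi-\'etale cover $A\times F\to N$, where $A$ is an abelian variety of dimension $k-\kappa(-K_N)$ and $F$ is of Fano type.
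\end{thm}

Choose a dense Zariski open set $B\subset\C^k$ with the following properties. Lemma \ref{lem:fibers} applies over $B$, the map $h|_{T^*U}$ is smooth over $B$, and each fiber over $B$, whether taken in $Z$ or in $T^*U$, has dense intersection with $T^*(U\cap N^\circ)$. A component $P$ of a fiber of $Z$ over a point of $B$ will be called a \emph{good fiber}.

Let $P^\circ$ be the corresponding component of the fiber in $T^*U$. The birational map from the smooth variety $P^\circ$ to the abelian variety $P$ is a morphism. It respects the hamiltonian fields, so it is \'etale, and hence an open immersion. We regard $P^\circ$ as a subset of $P$. By \ref{lem:tensors}, the map $\pi:P^\circ\to U$ is finite and surjective.

Let $D_P$ be the union of the divisorial components of $P-P^\circ$, and let $A_P$ be the identity component of the group of translations preserving $D_P$. Then $D_P$ is the pullback of an ample divisor on $P/A_P$, with affine complement $V_P$. (If $D_P$ is empty, $V_P$ is a point.) By Hartogs' theorem, $\OO(P^\circ)=\OO(V_P)$.

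\begin{lemma}\label{lem:iitaka}
The algebra $\OO(U)$ is finitely generated. If $Q=\Spec\OO(U)$, then $V_P\to Q$ is finite and surjective, and $\dim A_P=k-\kappa(-K_N)$. The ramification locus of $\pi:P^\circ\to U$ is the preimage of a proper closed subset of $V_P$.
\end{lemma}

\begin{proof}
The map $\pi$ is finite and flat, so characteristic polynomials show that $\OO(P^\circ)$ is integral over $\OO(U)$. Since $\OO(P^\circ)=\OO(V_P)$ is finitely generated, the Artin--Tate lemma shows that $\OO(U)$ is finitely generated and that $V_P\to Q$ is finite and surjective. We have $\OO(U)=\bigcup_jH^0(N,jW)$. Therefore $\dim V_P=\dim Q=\kappa(-K_N)$.

The Jacobian of $\pi$ is a section of $\pi^*K_U^{-1}$, because $P^\circ$ is parallelizable. As $K_U$ is torsion, a power of the Jacobian is a regular function on $P^\circ$, and so it comes from $V_P$.
\end{proof}

Put $a=k-\kappa(-K_N)$, and let $\psi:U\to Q$ be the natural map. We view $H_1(A_P,\Z)$ as a lattice in $Lie(A_P)$, so that its elements are invariant vector fields on $P$.

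\begin{lemma}\label{lem:rational}
Let $P$ and $P'$ be good fibers, possibly equal. There is a dense Zariski open set of points $x\in U$ such that
$$d\pi_p\bigl(H_1(A_P,\Q)\bigr)=d\pi_{p'}\bigl(H_1(A_{P'},\Q)\bigr)\subset T_xN$$
for all $p\in P^\circ$ and $p'\in P'^\circ$ lying over $x$.
\end{lemma}

\begin{proof}
For general $x$, the component $G$ of $\psi^{-1}(\psi(x))$ through $x$ is smooth. By \ref{lem:iitaka}, the component of $\pi^{-1}(G)$ through $p$ is $(p+A_P)\cap P^\circ$, and it is finite \'etale over $G$. Its complement in $p+A_P$ has codimension at least two, because the same holds for $P^\circ$ in $P-D_P$. Likewise for $p'$.

Let $G'$ be the component through $(p,p')$ of the fiber product of these two covers of $G$. By purity of the branch locus, $G'$ extends to a finite \'etale cover of $p+A_P$, and also to one of $p'+A_{P'}$. The two extensions are birational abelian varieties, so they are the same abelian variety $A'$. Both sides of the asserted equality are the image of $H_1(A',\Q)$.
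\end{proof}

We come to the main step. Fix a projective embedding of $N$.

\begin{prop}\label{prop:bounded}
There is a good fiber $P$ such that, for each $\gamma\in H_1(A_P,\Z)$, the vector $d\pi_p(\gamma)$ has bounded Fubini--Study length as $p$ ranges over $P^\circ$.
\end{prop}

\begin{proof}
Choose a point of $T^*(U\cap N^\circ)$ at which $(\pi,h)$ is \'etale, with image $(x_0,b_0)$, such that $b_0\in B$ and $\psi$ is smooth at $x_0$. Use $(\pi,h)$ to identify a neighborhood of this point with a product of small balls $\U\times\B$. For $b\in\B$, let $P_b$ be the good fiber containing $\U\times\{b\}$, and write $A_b=A_{P_b}$. The $P_b$ form a holomorphic family, so their homology groups can be identified.

At $(x,b)$, the isomorphism $d\pi:Lie(P_b)\to T_xN$ takes $Lie(A_b)$ into $\ker d\psi_x$. Both spaces have dimension $a$, so $Lie(A_b)=d\pi^{-1}(\ker d\psi_x)$ varies holomorphically with $b$. For a primitive sublattice $\Lambda\subseteq H_1(P_b,\Z)$ of rank $2a$, the condition $\Lambda\subset Lie(A_b)$ defines an analytic subset of $\B$. These countably many subsets cover $\B$, so one of them equals $\B$. Thus $\Lambda=H_1(A_b,\Z)$ is independent of $b$.

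For $\gamma\in\Lambda$, let $v_\gamma(x,b)=d\pi_{(x,b)}(\gamma)$. A basis $\gamma_1,\dots,\gamma_{2a}$ of $\Lambda$ gives a real basis of $\ker d\psi_x$. So
$$v_\gamma(x,b)=\sum_i r_i(x,b)\,v_{\gamma_i}(x,b_0)$$
for continuous real functions $r_i$. For fixed $b$, lemma \ref{lem:rational} says that $r_i(\cdot,b)$ is rational on a connected dense open subset of $\U$, so it is a rational constant. Then $r_i$ is continuous and rational on $\U\times\B$, so it is constant. Therefore $v_\gamma(x,b)=v_\gamma(x)$ does not depend on $b$.

On the other hand, the holomorphic function $\lambda(\gamma)$ on the compact variety $P_b$ is a constant $z_\gamma(b)$. Since $\lambda$ is the tautological form, we obtain
\begin{equation}\label{eq:period}
\langle\xi,v_\gamma(x)\rangle=z_\gamma(h(\xi))
\end{equation}
for every covector $\xi\in T_x^*N$ in the neighborhood $\U\times\B$.

The map $h:T^*_{x_0}N\to\C^k$ is finite. So the linear function $v_\gamma(x_0)$ on $T_{x_0}^*N$ satisfies an equation $\chi(v_\gamma(x_0),h)=0$, where $\chi(T,y)\in\C[y_1,\dots,y_k][T]$ is monic in $T$. Equation (\ref{eq:period}) at $x_0$ gives $\chi(z_\gamma(b),b)=0$ for all $b\in\B$. Now use (\ref{eq:period}) at an arbitrary $x\in\U$, and set $P=P_{b_0}$. It follows that
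$$\chi\bigl(\langle\xi,d\pi_p(\gamma)\rangle,\,h(\xi)\bigr)=0$$
for $(p,\xi)$ in a nonempty analytic open subset of $P^\circ\times_UT^*U$. This variety is irreducible, so the equation holds on all of it.

Finally, take $\xi=dg$, where $g$ is regular on an open set $N'\subseteq N$. Then $\langle dg,d\pi_p(\gamma)\rangle$ is a root of the monic polynomial $\chi(T,f_1(dg),\dots,f_k(dg))$. By \ref{lem:tensors}, its coefficients are regular on all of $N'$, including the singular points and the points of $W$. So its roots are bounded over compact subsets of $N'$. Cover $N$ by compact subsets of the standard affine charts, and let $g$ run through the affine coordinates.
\end{proof}

From now on, fix this fiber $P$ and put $A=A_P$.

\begin{lemma}\label{lem:H}
There are a normal projective variety $H$ with an action of $A$, a finite surjective morphism $e:H\to N$, and a dominant equivariant morphism $q:P^\circ+A\to H$ such that $e\circ q=\pi$ on $P^\circ$. For $y\in H$, let $\phi_y:A\to N$ be the map $t\mapsto e(t\cdot y)$. Then $y\mapsto\phi_y$ is generically injective, and $\phi_y^*\OO_N(1)$ is ample for every $y$. In particular, $A$ acts with finite stabilizers.
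\end{lemma}

\begin{proof}
For $p\in P^\circ$, the formula $\phi_p(t)=\pi(p+t)$ defines a map on a dense Zariski open subset of $A$. By \ref{prop:bounded}, its derivative is bounded independently of $p$, for a fixed flat metric on $A$. Removing a proper analytic subset does not change distances in $A$. So the $\phi_p$ are uniformly Lipschitz, and they extend continuously to $A$. By equicontinuity, $(t,p)\mapsto\phi_p(t)$ is continuous on $A\times P^\circ$. Being also a rational map on a smooth variety, it is a morphism.

We get a morphism $P^\circ\to\Hom(A,N)$, which extends equivariantly to $P^\circ+A$. The components of the scheme $\Hom(A,N)$ are quasiprojective, and its analytic topology is that of uniform convergence \cite{Do}. The image is constructible, so its Zariski closure equals its analytic closure, and this is compact by the Arzel\`a--Ascoli theorem. Let $H$ be the normalization of the closure. It is projective, $A$ acts on it by translating the source, and our morphism lifts to $q$.

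Let $e$ be evaluation at $0$. It is surjective because $\pi$ is dominant. Suppose that $e$ contracts a complete curve $\Gamma$. Then the map $\Gamma\times A\to N$ contracts $\Gamma\times\{0\}$, so by the rigidity lemma it factors through $A$. This contradicts the finiteness of $H\to\Hom(A,N)$. Thus $e$ is finite.

The map $y\mapsto\phi_y$ is the normalization, so it is generically injective. For $y\in q(P^\circ)$, the map $\phi_y$ is generically finite onto its image. So $\phi_y^*\OO_N(1)$ is big, and therefore ample since $A$ is abelian. The same holds for all $y$, because these line bundles are algebraically equivalent.
\end{proof}

\begin{lemma}\label{lem:etale}
The morphism $e$ is quasi-\'etale.
\end{lemma}

\begin{proof}
Let $D\subset H$ be a prime divisor.

Suppose first that $D$ is not $A$-invariant, so that $A\cdot D=H$. The largest open subset of $H$ over which $q$ is finite and \'etale is nonempty and invariant, so it meets $D$. Hence $D$ is dominated by a prime divisor $D'\subset P$ at whose general point $q$ is \'etale, and $D'$ is not invariant. The components of $D_P$ are invariant. By \ref{lem:iitaka}, so are the closures of the components of the ramification divisor of $\pi$. Thus the general point of $D'$ lies in $P^\circ$, and $\pi=e\circ q$ is \'etale there. It follows that $e$ is \'etale at the general point of $D$.

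Now suppose that $D$ is invariant. On a small polydisk about a general point of $D$, we can write $e(s,u)=(s^l,u)$ with $D=\{s=0\}$. Let $\tau(s,u)=(\zeta s,u)$, where $\zeta$ is a primitive $l$th root of unity. For $\gamma\in H_1(A,\Z)$, let $w_\gamma$ be the vector field on $H$ given by the action. The stabilizers are finite, so the fields $w_{\gamma_i}$ attached to a basis are linearly independent over $\R$ at every point.

If $y$ is general, then $y=q(p)$ and $\tau y=q(p')$ for points $p,p'\in P^\circ$ over the same general point of $N$. By \ref{lem:rational}, $\tau^*w_\gamma$ is a rational linear combination of the $w_{\gamma_i}$ at $y$. The coefficients are continuous on a connected dense open set, so they are constant, and the relation holds on the whole polydisk. Along $D$, the field $w_\gamma$ is tangent to $D$, which $\tau$ fixes pointwise. Therefore $\tau^*w_\gamma=w_\gamma$ along $D$, and hence everywhere.

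So $\tau$ commutes with the action of small $t\in A$, and
$$\phi_{\tau y}(t)=e(\tau(t\cdot y))=\phi_y(t).$$
This forces $\phi_{\tau y}=\phi_y$. Generic injectivity gives $l=1$.
\end{proof}

\begin{lemma}\label{lem:big}
If $F$ is of Calabi--Yau type and $-K_F$ is big, then $F$ is of Fano type.
\end{lemma}

\begin{proof}
Let $(F,\Delta)$ be klt with $\Delta\sim_\Q-K_F$. By Kodaira's lemma, $\Delta\sim_\Q D_1+D_2$ with $D_1$ ample and $D_2$ effective. The divisor $D_2-\Delta$ is $\Q$-Cartier. So for small rational $\delta>0$, the effective divisor $\Delta'=\Delta+\delta(D_2-\Delta)$ gives a klt pair, and $K_F+\Delta'\sim_\Q-\delta D_1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:split}]
We split off $A$ as in the theorem of Nishi and Matsumura. Fix $y_0\in H$, let $L=\phi_{y_0}^*\OO_N(1)$, and define
$$\alpha:H\to\Pic^0(A),\qquad \alpha(y)=\phi_y^*\OO_N(1)\otimes L^{-1}.$$
Then $\alpha(t\cdot y)=\alpha(y)+\varphi_L(t)$, where $\varphi_L:A\to\Pic^0(A)$ is the isogeny defined by $L$. So the action map $A\times\alpha^{-1}(0)\to H$ is the base change of $\varphi_L$, and it is finite \'etale. In particular $\alpha^{-1}(0)$ is normal. If $F$ is one of its components, then $A\times F\to N$ is quasi-\'etale by \ref{lem:etale}.

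Plurianticanonical forms on $N$ pull back to $A\times F$, where they come from $F$. Hence $\kappa(-K_F)\ge\kappa(-K_N)=\dim F$. The pair given by \ref{prop:CY} pulls back to a klt Calabi--Yau pair on $A\times F$ \cite[5.20]{KM}, and this restricts to one on a general slice $\{t\}\times F$. Now apply \ref{lem:big}.
\end{proof}

\section{Moduli of Higgs bundles}

Let $C$ be a smooth projective curve of genus at least two, and let $\M=M_{Dol}(C,n)$ be the moduli space of semistable Higgs bundles $(E,\theta)$ of rank $n$ and degree zero. We recall the following results of Hitchin \cite{H1,H2}, Simpson \cite{S1,S2} and Fujiki \cite{F}.

\begin{thm}\label{thm:higgs}
The space $\M$ is quasiprojective, with a $\C^*$-action given by scaling $\theta$. The Hitchin map $(E,\theta)\mapsto(\tr\theta^i)_{1\le i\le n}$ is proper. There is a homeomorphism from $\M$ to the affine character variety $M_B(C,n)$, which takes the stable locus $\M^s$ to the irreducible representations and $M_V(C,n)=\{\theta=0\}$ to the unitary ones.

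The $L^2$ metric on $\M^s$ is hyperk\"ahler, where $I$ is the complex structure of $\M$ and $J$ is that of $M_B(C,n)$. The form $\omega=\omega_J+\sqrt{-1}\,\omega_K$ is algebraic of weight one. A positive multiple of $\|\theta\|^2_{L^2}$ is a K\"ahler potential for $J$.
\end{thm}

Here norms are taken with respect to the harmonic metric on $E$ and a fixed metric on $C$. If $r(\theta)$ is the maximum over $C$ of the norms of the eigenvalues of $\theta$, then
\begin{equation}\label{eq:simpson}
\sup_C|\theta|\le c\,(1+r(\theta)),
\end{equation}
with $c$ depending only on $C$ and $n$. This is a form of Simpson's estimate \cite[2.7]{S1}. Indeed, at a maximum of $|\theta|^2$, the Bochner formula gives $|[\theta,\theta^*]|^2\le c_1|\theta|^2$. A normal nilpotent matrix is zero, so by homogeneity we also have $|\theta|^2\le c_2(|[\theta,\theta^*]|+r(\theta)^2)$. These two inequalities imply (\ref{eq:simpson}).

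Call a subset of $\M$ \emph{doubly closed} if it is Zariski closed in both $\M$ and $M_B(C,n)$. The use of Verbitsky's theorem for such sets is due to Arapura \cite{Ar}, following Deligne and Simpson in rank one.

\begin{thm}\label{thm:cone}
Let $\Sigma\subseteq\M$ be doubly closed and $\C^*$-invariant. Let $N_0$ be a positive dimensional irreducible component of $\Sigma\cap M_V(C,n)$ which contains a stable bundle. Then the normalization of $N_0$ has an integrable completion.
\end{thm}

The proof takes up the rest of the section. Let $S$ be an irreducible component of $\Sigma\subseteq\M$ containing $N_0$. By \ref{lem:branches}, the smooth locus of $\Sigma\cap\M^s$ is the same for $I$ and $J$. The set $S$ is the closure of one of its connected components, so $S$ is also a component for the Betti structure. Its dimension is even, say $2k$.

Let $Z$ be the normalization of $S\subseteq\M$. The $\C^*$-action lifts to $Z$. By \ref{lem:branches}, the preimage $Z^s$ of the stable locus is smooth, and it is immersed in $\M^s$ as a quaternionic submanifold. In particular, $\omega$ is symplectic on $Z^s$.

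\begin{lemma}\label{lem:volume}
The form $\omega$ extends to a symplectic form on $Z_\reg$, and compact subsets of $Z$ have finite volume.
\end{lemma}

\begin{proof}
For each nontrivial partition $n=\sum n_i$, consider the set of tuples in $\prod M^s_{Dol}(C,n_i)$ whose direct sum lies in $S$. It is analytic for $I$ and $J$, so its components have even dimension. The direct sum maps have finite fibers, and the images of these sets cover $S-\M^s$ exactly. Hence $S-\M^s$ has no component of dimension $2k-1$. So $Z-Z^s$ has codimension at least two, which gives the first assertion.

On the smooth locus of $S\cap\M^s$, the measure $|\omega^k|^2$ is a constant multiple of $\omega_J^{2k}$. Give $S$ its Betti structure, and choose a resolution $\tilde S\to S$. The K\"ahler potential of \ref{thm:higgs} pulls back to a smooth plurisubharmonic function $u$ on a dense Zariski open subset of $\tilde S$. By (\ref{eq:simpson}), $u$ is locally bounded on $\tilde S$, so it extends to a locally bounded plurisubharmonic function. The measure $(dd^cu)^{2k}$ is then locally finite by the Chern--Levine--Nirenberg inequality \cite{BT}.
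\end{proof}

Versions of the next lemma appear in \cite[\S 4]{Ar} and \cite{Bi}. The dimension bound is Arapura's argument. We deduce the commutativity from a growth estimate.

\begin{lemma}\label{lem:commute}
There is a proper morphism $h=(f_1,\dots,f_k):Z\to\C^k$ whose components Poisson commute and have the same positive weight, and $\dim h^{-1}(0)\le k$.
\end{lemma}

\begin{proof}
A complete subvariety of dimension $j$ in the quasiprojective variety $S$ has a nonzero class in $H_{2j}(S,\Q)$. But $S$ is homeomorphic to an affine variety of dimension $2k$, so this group vanishes for $j>k$ \cite{N}. Thus the fibers of the Hitchin map on $Z$ have dimension at most $k$.

A linear coordinate of weight $i$ of the Hitchin map has the form $f=\int_C\mu\tr\theta^i$ for a fixed smooth tensor $\mu$. On a tangent vector with harmonic representative $(\dot{\bar\partial},\dot\theta)$, we have $df=i\int_C\mu\tr(\theta^{i-1}\dot\theta)$. By (\ref{eq:simpson}), the norm of $df$ at $(E,t\theta)$ is $O(|t|^{i-1})$ as $t\to\infty$.

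Let $g$ be another such coordinate, of weight $j$. The manifold $Z^s$ is hyperk\"ahler for the induced metric, so its own Poisson bracket satisfies $|\{f,g\}|\le c\,|df|\,|dg|$. Hence $\{f,g\}=O(|t|^{i+j-2})$ along each orbit. However, $\{f,g\}$ has weight $i+j-1$. So it is zero.

The image of $Z$ under the Hitchin map is a closed weighted cone. Its dimension is at least $k$ by the first paragraph, and at most $k$ by commutativity. Take for the $f_i$ a homogeneous system of parameters of equal weight for this cone.
\end{proof}

It remains to check \ref{def:completion}(c). Let $Z^0$ be the union of the invariant affine open subsets of $Z$ whose coordinate rings have no negative weights, and let $N$ be the fixed locus of $Z^0$.

\begin{lemma}\label{lem:source}
The variety $N$ is the normalization of $N_0$. It has dimension $k$, lies in $h^{-1}(0)$, and satisfies \ref{def:completion}(c).
\end{lemma}

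\begin{proof}
Let $z\in Z$ lie over a stable point $(E,0)$ of $N_0$. It is fixed by $\C^*$, and $T_zZ$ is an invariant subspace of
$$H^1(C,\End E)\oplus H^0(C,\End E\otimes K_C).$$
The group acts on these summands by $1$ and $t$. Since $\omega$ has weight one and is nondegenerate on $T_zZ$, both eigenspaces in $T_zZ$ have dimension $k$. Linearizing the action, we see that all points near $z$ have limits near $z$ as $t\to0$.

By Sumihiro's theorem, $Z$ is covered by invariant affine open sets $V=\Spec R$. If a nonempty analytic open set of points of $V$ have their limits in $V$, then $R$ has no negative weights. Thus $z\in Z^0$. When $R$ has no negative weights, $V\cap N=\Spec R_0$ is normal, and $V$ is exactly the set of points with limit in $V\cap N$. So taking limits defines an affine morphism $\pi:Z^0\to N$ of the form required in (c), and $N$ is normal and irreducible of dimension $k$.

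If an invariant affine open set $V$ meets $N$, then it contains $\pi^{-1}(V\cap N)$, and so $V\subseteq Z^0$. This shows that $N$ is closed in $Z$. It consists of fixed points, so it lies in $h^{-1}(0)$ and is projective.

Near $(E,0)$, the fixed locus of $\M^s$ is $M_V(C,n)$. So the image of $N$ is an irreducible closed subset of $\Sigma\cap M_V(C,n)$. It contains $N_0$, so it equals $N_0$. If $z$ lies over a general point $x\in N_0$, then $T_zZ$ contains $T_xN_0$ as a lagrangian subspace, and therefore $T_zZ=T_xN_0\oplus JT_xN_0$. By \ref{lem:branches}, this determines the branch of $S$, and hence the point $z$. Thus the finite map $N\to N_0$ is birational.

Finally, let $N^\circ=N\cap Z^s$. The set $\pi^{-1}(N^\circ)$ lies in $Z^s$, so it is smooth, and $\C^*$ acts on the normal bundle of $N^\circ$ by scalar multiplication. Hence it is a vector bundle over $N^\circ$. The form $\lambda=\iota_\epsilon\omega$ has weight one and is killed by $\iota_\epsilon$. In local bundle coordinates it must be $\sum a_{ij}(x)\xi_i\,dx_j$. So it is the pullback of the tautological form under a linear map $\pi^{-1}(N^\circ)\to T^*N^\circ$. This map is an isomorphism, because $d\lambda=\omega$ is nondegenerate.
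\end{proof}

Lemmas \ref{lem:volume}, \ref{lem:commute} and \ref{lem:source} prove theorem \ref{thm:cone}.

\section{Moduli of vector bundles}

Let $X$ be a smooth projective variety. A general complete intersection of high degree in $X\times\PP^2$ gives a curve $C$ of genus at least two and a map $C\to X$ which is surjective on fundamental groups. The induced map $M_B(X,n)\to M_B(C,n)$ is a closed embedding. A representation is irreducible, or unitary, if and only if its pullback is.

Simpson's homeomorphism $M_{Dol}(X,n)\cong M_B(X,n)$ is compatible with pullback \cite{S1,S2}. So the $\C^*$-equivariant morphism $M_{Dol}(X,n)\to\M$ is injective and proper, and therefore finite. Its image $\Sigma_X$ is doubly closed and invariant. The morphism $M_V(X,n)\to\Sigma_X\cap M_V(C,n)$ is finite and bijective, so it identifies the normalizations of the components.

\begin{proof}[Proof of theorem \ref{thm:main}]
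For a component containing a stable bundle, apply \ref{thm:cone} to $\Sigma_X$ and then \ref{thm:split}.

Every point of $M_V(X,n)$ is represented by a direct sum of stable bundles with vanishing Chern classes. So an arbitrary component is the image, under direct sum, of a product $\prod_iM_i^{m_i}$. Here the $M_i$ are distinct components of spaces $M_V(X,n_i)$, and each contains a stable bundle. Let $N_i$ be the normalization of $M_i$. The stable summands of a bundle are unique, and a general point of $M_i$ lies on no other component. Hence the map from $\prod\Sym^{m_i}N_i$ to our component is finite and birational, and
$$N=\prod_i\Sym^{m_i}N_i.$$

The conclusion of the theorem is preserved by products, so consider one factor. If $\dim N_i\ne1$, then $N_i^{m_i}\to\Sym^{m_i}N_i$ is quasi-\'etale, and we are done by the first case. If $\dim N_i=1$, the first case shows that $N_i$ is rational or elliptic. Then $\Sym^{m_i}N_i$ is either $\PP^{m_i}$ or an \'etale quotient of $N_i\times\PP^{m_i-1}$.
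\end{proof}

\begin{proof}[Proof of corollary \ref{cor:main}]
Let $\rho:A\times F\to N$ be the cover. A variety of Fano type is of Calabi--Yau type, so there is a klt Calabi--Yau boundary $\Delta$ on $A\times F$. Put $\Delta_N=\rho_*\Delta/\deg\rho$. Then $K_N+\Delta_N\sim_\Q0$. The Galois closure of $\rho$ is quasi-\'etale, and on it the pullback of $\Delta_N$ is the average of the conjugates of the pullback of $\Delta$. The klt condition is convex, so $(N,\Delta_N)$ is klt by \cite[5.20]{KM}. This gives (1), by \cite[5.22]{KM}. Part (2) is then the Kawamata--Viehweg vanishing theorem.

Since $H^1(F,\OO_F)=0$, we have $\rho^*L=L_A\boxtimes L_F$. The section ring of $L_F$ is finitely generated, because a small $\Q$-factorialization of $F$ is a Mori dream space \cite[1.3.2]{BCHM}. So is that of $L_A$, because either $L_A$ is semiample or none of its positive powers has a section. Hence their Segre product, which is the section ring of $\rho^*L$, is finitely generated. The trace makes the section ring of $L$ a direct summand of it, and (3) follows.

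By purity, $\rho^{-1}(N_\reg)$ is a finite \'etale cover of $N_\reg$. It is open in the normal variety $A\times F$, so its fundamental group maps onto $\pi_1(A)$. Under the hypothesis of (4), $A$ is therefore a point. Then $-K_N$ is big, and \ref{lem:big} applies.
\end{proof}

Other choices of $\Sigma$ give further cases. In rank one, the second of these recovers the theorem of Green and Lazarsfeld \cite{GL} that cohomology support loci are unions of translates of abelian subvarieties.

\begin{cor}
The conclusions of \ref{thm:main} and \ref{cor:main} hold for the normalization of the closure of any irreducible component of
\begin{enumerate}
\item the set of stable $E\in M_V(X,n)$ with a given determinant, or
\item the set of stable $E\in M_V(X,n)$ with $h^q(X,\Omega_X^p\otimes E)\ge m$.
\end{enumerate}
\end{cor}

\begin{proof}
The local systems with a given unitary determinant form a doubly closed invariant subset of $\Sigma_X$. The same is true of the semisimple local systems $V$ with $\dim H^{p+q}(X,V)\ge m'$, by \cite[\S\S 4, 6]{Ar}. On stable bundles, this Betti number is a sum of Hodge numbers, each of which is upper semicontinuous. So, as observed in \cite{Ar}, a component of the set in (2) is a component of the locus of stable bundles with $\dim H^{p+q}\ge m'$, where $m'$ is the generic value on that component. Now apply \ref{thm:cone} and \ref{thm:split}. The proof of \ref{cor:main} uses only the existence of the cover.
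\end{proof}

\section{Examples}

The first example shows that ``\'etale in codimension one'' cannot be replaced by ``\'etale'' in theorem \ref{thm:main}.

\begin{ex}
Let $T$ be an abelian surface, and let $Y$ be a K3 surface with a fixed point free involution $\sigma$. The quotient $X$ of $T\times Y$ by $(-1,\sigma)$ is smooth, and $\pi_1(X)=\Z^4\rtimes\{\pm1\}$. The irreducible representations of rank two are induced from characters $\chi\ne\chi^{-1}$ of $\Z^4$, and $\chi$ is determined up to inversion. Taking direct images of flat line bundles, we see that $M_V(X,2)$ has a component whose normalization is the singular Kummer surface $\Pic^0(T)/\pm1$. This is simply connected and has trivial canonical class. So no \'etale cover of it is the product of an abelian variety and a variety of Fano type.
\end{ex}

The second shows that $F$ cannot be required to be Fano, or even to have nef anticanonical class.

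\begin{ex}
For suitable rational weights, the moduli space of rank two parabolic bundles on $\PP^1$ with seven marked points is the blow up $N$ of $\PP^4$ at seven points \cite{Ba,Mk}. It is a component of the space of unitary representations of the fundamental group of an orbifold sphere. As in \cite{Ba}, this group is the fundamental group of an elliptic surface $X$ with seven multiple fibers, and pullback identifies $N$ with the normalization of a component of $M_V(X,2)$. Since $N$ is smooth and simply connected, $A$ is a point and $F=N$. But $-K_N$ has degree $5-3-3=-1$ on the strict transform of a line through two of the seven points.
\end{ex}

\end{document}
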